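\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}

\newcommand{\T}{\mathcal{T}}
\newcommand{\CG}{\mathcal{C}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\Th}{\mathcal{TH}}
\newcommand{\COB}{\mathcal{COB}}
\newcommand{\UE}{\mathcal{UE}}
\newcommand{\FIL}{\mathcal{FIL}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\dd}{\hat d}

\begin{document}

\title[Higher Connectivity of Thick Laminations]{Higher Connectivity of
  Thick Laminations, and Its Exact Range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $S$ be an oriented surface of genus $g$ with $p$ punctures, whose
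complexity $\xi=3g-3+p$ is at least $2$. The projective measured
laminations on $S$ form a sphere $\PML$ of dimension $2\xi-1$. This
article determines the range of dimensions in which every sphere of
thick laminations bounds a disc of thick laminations.

Fix a basepoint $X_0$ in the Teichm\"uller space $\T$, and write
$R_\lambda$ for the Teichm\"uller ray from $X_0$ with vertical
lamination $\lambda$. Let $\T_\epsilon\subset\T$ consist of the
hyperbolic surfaces with systole at least $\epsilon$. Thickness can be
required along the whole ray, or only asymptotically:
\[ \Th_\epsilon=\{\lambda : R_\lambda\subset\T_\epsilon\},\qquad
   \COB_\epsilon=\{\lambda:\liminf_{t\to\infty}
   \mathrm{sys}(R_\lambda(t))\geq\epsilon\}. \]
Laminations in $\Th_\epsilon$ are called \emph{$\epsilon$--thick}. Each
of the two families exhausts the set $\COB$ of \emph{cobounded}
laminations. By Masur's criterion \cite{Mas92} we have
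$\COB\subset\UE\subset\FIL$, where $\FIL\subset\PML$ is the set of
filling laminations and $\UE$ the set of uniquely ergodic filling
laminations.

Chaika and Hensel \cite{Paths} proved that $\UE$ and $\COB$ are
path-connected and locally path-connected if $g\geq5$, or if $g\geq2$
and $p\geq1$. Using those paths as input, they obtained in \cite{Thick}
a uniform statement for closed surfaces: any two points of
$\Th_\epsilon$ are joined by a path in $\Th_\delta$, where $\delta$
depends on $\epsilon$ but not on the points. It follows that the Morse
boundary of the mapping class group is path-connected. Spheres of thick
laminations of higher dimension had been constructed by Leininger and
Schleimer \cite{LS14}, but we know of no earlier result on filling loops
or spheres.

Our first theorem extends the uniform statement to every surface with
$\xi\geq2$, and from paths to discs of dimension up to $\xi-1$.

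\begin{thm}\label{thm:main}
  There is $\epsilon_0=\epsilon_0(S)>0$, and for every $\epsilon>0$
  there is $\delta=\delta(S,\epsilon)>0$, so that the following holds.
  Let $P$ be a finite simplicial complex of dimension at most $\xi-1$,
  and $Q\subset P$ a nonempty closed subset. Then every continuous map
  $f:Q\to\UE$ has a continuous extension $F:P\to\UE$ so that
  \begin{enumerate}[i)]
  \item $F(P\setminus Q)\subset\COB_{\epsilon_0}$, and
  \item if $f(Q)\subset\Th_\epsilon$, then $F(P)\subset\Th_\delta$.
  \end{enumerate}
  In particular, for $k\leq\xi-2$ every $k$--sphere of
  $\epsilon$--thick laminations bounds a disc of $\delta$--thick
  laminations.
\end{thm}

The bound on the dimension is optimal for every surface. One dimension
higher, filling is impossible even if thickness is given up altogether.
We write $\partial\CG$ for the Gromov boundary of the curve graph $\CG$,
which is the quotient of $\FIL$ obtained by forgetting measures.

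\begin{thm}\label{thm:sharp}
  For some $\epsilon>0$ there is a continuous map
  $\sigma:\Sph^{\xi-1}\to\Th_\epsilon\cap\COB_{\epsilon_0}$ which is
  null-homotopic neither in $\FIL$ nor in $\partial\CG$.
\end{thm}

Together, these theorems give the exact connectivity of the spaces
studied in \cite{Paths,Thick}.

\begin{cor}\label{cor:sets}
  Any set $Y$ with $\COB_{\epsilon_0}\subset Y\subset\UE$ is
  $(\xi-2)$--connected and locally $(\xi-2)$--connected, and
  $\pi_{\xi-1}(Y)\neq0$. This applies to $\UE$, to $\COB$, and to
  $\COB_\epsilon$ for every $\epsilon\leq\epsilon_0$.
\end{cor}

\begin{cor}\label{cor:morse}
  The Morse boundary of Teichm\"uller space, and of the mapping class
  group of $S$, is $(\xi-2)$--connected and locally path-connected, and
  its homotopy group in degree $\xi-1$ is nontrivial.
\end{cor}

It is asked in \cite{Paths} whether $\UE$ and $\COB$ are simply
connected in large genus. By Corollary~\ref{cor:sets} this holds exactly
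when $\xi\geq3$, and so for all closed surfaces of genus at least $2$.
The corollary also shows, with no loss in the constant, that the
$\epsilon$--cobounded laminations are path-connected for small
$\epsilon$, which is another question raised there.

The range in Theorem~\ref{thm:main} has appeared before. Gabai
\cite{Gab09,Gab14} proved that $\partial\CG$ is $(\xi-2)$--connected and
locally $(\xi-2)$--connected. For punctured spheres he showed that it is
the N\"obeling space of dimension $\xi-1$, so that the range is optimal
in that case. Theorem~\ref{thm:sharp} shows that it is optimal in every
genus. In particular, if $\partial\CG$ is always a N\"obeling space, as
Hensel and Przytycki conjectured \cite{HP}, then its dimension must be
$\xi-1$. We do not use Gabai's connectivity theorem, and our method
gives a quantitative form of it.

\begin{thm}\label{thm:linear}
  Equip $\partial\CG$ with a visual metric. There is $C>0$ so that for
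  $k\leq\xi-2$, every continuous map $f:\Sph^k\to\partial\CG$ extends to
  a continuous map $F:\DD^{k+1}\to\partial\CG$ with
  $\operatorname{diam}F(\DD^{k+1})\leq C\operatorname{diam}f(\Sph^k)$.
\end{thm}

The case $k=0$ is Wright's linear connectivity theorem \cite{Wright}.
The case $k=1$ was anticipated, for large complexity, by Cao and Prakash
\cite{CP}. We do not estimate $\delta$ in terms of $\epsilon$, and we do
not determine the dimension or homeomorphism type of the Morse boundary.

\subsection{Outline of proof}
The central statement is Theorem~\ref{thm:push}: a family of points in
the thick part of $\T$ with at most $\xi-1$ parameters can be moved by a
bounded Teichm\"uller distance, so that every point gets further from
$X_0$ in the curve graph. Repeating this, each point traces out a
quasigeodesic in the curve graph with bounded steps in $\T$, and so
converges to a thick lamination. This way of certifying thickness is the
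one used in \cite{Thick}. Pushing outwards repeatedly to reach the
boundary goes back to Bestvina and Mess \cite{BM}, and was used for paths
in the curve graph by Wright \cite{Wright}.

The new ingredient is complex analysis. The Bers embedding realises $\T$
as a pseudoconvex domain in $\CC^\xi$. A sequence which leaves every
compact set without making progress in the curve graph can only
accumulate at cusps, and the cusps lie on countably many complex
hypersurfaces which miss $\T$. So there is a plurisubharmonic function
which tends to $-\infty$ at all cusps. Its critical points have index at
most $\xi$. As in the proof of the Lefschetz theorem by Andreotti and
Frankel \cite{AF}, discs of dimension less than $\xi$ can therefore be
pushed towards the boundary of $\T$ while staying away from the cusps.

For Theorem~\ref{thm:sharp} we observe that the laminations fixed by a
reflection of $S$ form a $(\xi-1)$--sphere in $\PML$, and that none of
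them is filling. Borsuk's theorem on odd maps then provides a sphere of
thick laminations which links it.

\subsection{Outline of paper}
Section~\ref{sec:tools} recalls what we need about curve graphs, thick
geodesics and the Bers embedding. Section~\ref{sec:push} proves the
pushing theorem. In Section~\ref{sec:discs} we deduce
Theorems~\ref{thm:main} and~\ref{thm:linear}. Section~\ref{sec:sharp}
proves Theorem~\ref{thm:sharp} and Corollary~\ref{cor:sets}, and
Section~\ref{sec:morse} treats Morse boundaries.

\section{Tools}\label{sec:tools}
The results of this section are known, and we state them in the form in
which they will be used. A \emph{curve} is an essential, non-peripheral
simple closed curve, and $\ell_\gamma$ is the hyperbolic length of a
curve $\gamma$. We write $\Mod$ for the mapping class group and $d$ for
the Teichm\"uller metric. By Mumford's theorem, $\Mod$ acts cocompactly
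on each $\T_\epsilon$. A \emph{polyhedron} is a locally finite simplicial
complex; open subsets of finite complexes are polyhedra. All maps are
continuous.

\subsection{Curve Graphs}
It is convenient to measure curve graph distances on $\T$ itself. Fix
$\epsilon_1>0$ so small that distinct curves of length at most
$3\epsilon_1$ on a hyperbolic surface are disjoint. For each curve
$\gamma$, attach to $\T$ a cone point at distance $1/2$ from all points
of $\{\ell_\gamma\leq3\epsilon_1\}$. Let $\dd$ be the restriction to $\T$
of the resulting path metric. It is $\Mod$--invariant, and $\dd\leq d$.

\begin{thm}[{\cite{MM}, \cite{Kla}; see also \cite[Section~1]{Gab14}}]
  \label{thm:cg}\
  \begin{enumerate}[a)]
  \item The space $(\T,\dd)$ is Gromov hyperbolic, and choosing a
    systole gives a quasi-isometry to $\CG$. Teichm\"uller geodesics are
    uniform unparametrised quasigeodesics for $\dd$.
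  \item Forgetting the measure is a continuous closed surjection
    $\FIL\to\partial\CG$ whose fibres are compact convex cells. If
    $\lambda$ is filling, then $R_\lambda(t)$ converges in $(\T,\dd)$ to
    the image of $\lambda$ in $\partial\CG$.
  \end{enumerate}
\end{thm}

By b), the map $\UE\to\partial\CG$ is a homeomorphism onto its image, and
we regard $\UE$ as a subspace of both $\PML$ and $\partial\CG$. By a),
there is $C_0=C_0(S)$ so that
\begin{equation}\label{eq:reverse}
  \dd(X,Y)+\dd(Y,Z)\leq\dd(X,Z)+C_0
\end{equation}
whenever $Y$ lies on the Teichm\"uller geodesic $[X,Z]$.

We put
\[ h(X)=\dd(X_0,X),\qquad
   (X\cdot Y)=\tfrac12\big(h(X)+h(Y)-\dd(X,Y)\big), \]
and extend this Gromov product to $\partial\CG$ as usual. The
construction of visual metrics \cite[III.H.3]{BH} gives constants
$\kappa,C_1>0$ and a symmetric function $d_\infty$ on pairs of points in
$\T\cup\partial\CG$ which satisfies the triangle inequality and
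\[ C_1^{-1}e^{-\kappa(X\cdot Y)}\leq d_\infty(X,Y)\leq
   e^{-\kappa(X\cdot Y)}. \]
It restricts to a visual metric on $\partial\CG$, and a sequence $X_i$
converges to $\lambda\in\partial\CG$ exactly if
$d_\infty(X_i,\lambda)\to0$. For $X,Y\in\T$ and
$Z\in\T\cup\partial\CG$, the inequalities
$(X\cdot Y)\geq h(X)-\dd(X,Y)$ and $(X\cdot Z)\leq h(X)$ give
\begin{equation}\label{eq:visual}
  d_\infty(X,Y)\leq e^{\kappa\dd(X,Y)}e^{-\kappa h(X)},\qquad
  e^{-\kappa h(X)}\leq C_1d_\infty(X,Z).
\end{equation}

\subsection{Teichm\"uller Spaces}\label{sec:teich}
We call a sequence $Y_0,Y_1,\ldots$ in $\T$ \emph{$\nu$--fast} if for all
$i,j$ we have
\[ d(Y_j,Y_{j+1})\leq\nu,\qquad \dd(Y_i,Y_j)\geq|i-j|/\nu-\nu. \]
Such a sequence is a quasigeodesic for both metrics, and converges to a
point of $\partial\CG$. It lies in a thick part depending only on $\nu$,
since each set $\{\ell_\gamma\leq3\epsilon_1\}$ has $\dd$--diameter at
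most $1$.

\begin{thm}[\cite{Ham}, \cite{Minsky}]\label{thm:fast}\
  \begin{enumerate}[a)]
  \item For every $\nu$ there is $\epsilon>0$ so that the limit of a
    $\nu$--fast sequence $(Y_j)$ is a cobounded lamination $\lambda$,
    and the ray from $Y_0$ with vertical lamination $\lambda$ lies in
    $\T_\epsilon$.
  \item For every $\epsilon>0$ there is $\nu$ so that the integer points
    on a Teichm\"uller ray in $\T_\epsilon$ form a $\nu$--fast sequence.
  \end{enumerate}
\end{thm}

Hamenst\"adt states a) in terms of a thick geodesic at bounded Hausdorff
distance. Minsky's stability theorem then shows that the segments
$[Y_0,Y_j]$ are uniformly thick, and the ray is their limit.

Adding one point at the start of a fast sequence shows that
$\Th_\epsilon$ is contained in some $\Th_\delta$ defined by any other
given basepoint. The set $\COB_\epsilon$ does not depend on the
basepoint at all, because rays with the same vertical lamination in
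$\UE$ are asymptotic \cite{Mas80}.

We also need to return to the thick part without moving in the curve
graph. The following is a variant of the retraction of Ji and Wolpert
\cite{JW}.

\begin{lem}\label{lem:theta}
  There is a $\Mod$--equivariant map $\Theta:\T\to\T_{\epsilon_1}$ with
  $\dd(X,\Theta(X))\leq1$ for all $X$.
\end{lem}
\begin{proof}
  Let $\chi:(0,\infty)\to[0,1]$ be smooth, equal to $1$ on
  $(0,\epsilon_1]$ and to $0$ on $[2\epsilon_1,\infty)$. We look for a
  smooth vector field $V$ which vanishes on $\T_{2\epsilon_1}$, and
  satisfies $V\ell_\gamma=\chi(\ell_\gamma)$ wherever
  $\ell_\gamma<3\epsilon_1$. Near a point $X$ we can take
  $\sum\chi(\ell_\gamma)\,\partial/\partial\ell_\gamma$, summed over the
  curves with $\ell_\gamma(X)\leq3\epsilon_1$, in Fenchel--Nielsen
  coordinates for a pants decomposition containing them. The conditions
  on $V$ are convex and invariant, so a partition of unity and averaging
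  over finite stabilisers give a global $\Mod$--invariant $V$.

  The systole does not decrease along the flow of $V$, so the flow
  exists for all positive times. Let $\Theta$ be its
  time--$\epsilon_1$ map. Curves shorter than $\epsilon_1$ grow at unit
  speed, so $\Theta$ has image in $\T_{\epsilon_1}$. If
  $\Theta(X)\neq X$, then some curve has length less than $2\epsilon_1$
  on $X$, and it has length at most $2\epsilon_1$ on $\Theta(X)$. Thus
  $\dd(X,\Theta(X))\leq1$.
\end{proof}

\subsection{The Bers Embedding}
Fix a Bers embedding, and use it to identify $\T$ with a bounded domain
in $\CC^\xi$. We write $|\cdot|$ for the Euclidean norm and
$\overline\T$ for the closure. The domain is pseudoconvex \cite{BE}, so
we can fix a smooth, strictly plurisubharmonic function
$\varphi:\T\to\mathbb{R}$ with compact sublevel sets.

Each $z\in\CC^\xi$ defines a projective structure, with holonomy
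$\rho_z:\pi_1(S)\to\mathrm{PSL}_2(\CC)$. For each curve $\gamma$, the
function
\[ t_\gamma(z)=\operatorname{tr}^2\rho_z(\gamma)-4 \]
is entire. It has no zeros in $\T$, where the holonomy is quasi-Fuchsian
\cite{Bers}. A point of $\overline\T$ at which some $t_\gamma$ vanishes
is called a \emph{cusp}.

\begin{thm}[\cite{Bon}, \cite{BCM}, {\cite[Theorem~1.1]{BBCM}}]
  \label{thm:bers}
  There is a bijection $e$ from the set of points of
  $\overline\T\setminus\T$ which are not cusps to $\partial\CG$, with the
  following property. A sequence in $\T$ converges in $\CC^\xi$ to such
  a point $z$ if and only if it converges in $(\T,\dd)$ to $e(z)$.
\end{thm}

Let us indicate how this is contained in the references (see also
\cite{LS09}). All representations in $\overline\T$ have the same Riemann
surface as their bottom end invariant. By Bonahon's theorem, the top end
invariant of a boundary point $z$ is a filling lamination $e(z)$ exactly
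if $z$ is not a cusp. By the ending lamination theorem, $e(z)$
determines $z$. Finally, \cite[Theorem~1.1]{BBCM} for the full surface
says that if $X_i\to z$ in $\overline\T$, then the short curves of $X_i$
converge to $\lambda\in\partial\CG$ if and only if $\lambda$ is the top
end invariant of $z$. Since $\overline\T$ is compact, the statement
follows.

\section{Pushing Families Outwards}\label{sec:push}
In this section we prove the following.

\begin{thm}\label{thm:push}
  There is $D=D(S)\geq1$ with the following property. Let $U$ be a
  polyhedron of dimension at most $\xi-1$, let
  $u:U\to\T_{\epsilon_1}$ be a map, and let $O\in\T$. Then there is a
  map $u':U\to\T_{\epsilon_1}$ so that for all $x\in U$,
  \[ d(u(x),u'(x))\leq D,\qquad \dd(O,u'(x))\geq\dd(O,u(x))+1. \]
\end{thm}

The statement does not involve $X_0$, so constants in the proof are
allowed to depend on it.

\subsection{A Lefschetz Lemma}
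We begin with a relative version of the argument of Andreotti and
Frankel. Statements of this type are classical (compare \cite{GM}), and
we prove the one we need.

\begin{lem}\label{lem:lefschetz}
  Let $w:\T\to\mathbb{R}$ be smooth and strictly plurisubharmonic, let
  $a<b$ and $c$ be real numbers, and let $0\leq k\leq\xi-1$. Suppose
  that $f:\DD^k\to\{w>c,\ \varphi<b\}$ maps $\partial\DD^k$ into
  $\{\varphi>a\}$. Then $f$ is homotopic rel boundary, within
  $\{w>c,\ \varphi<b\}$, to a map into $\{\varphi>a\}$.
\end{lem}
\begin{proof}
  The hypotheses persist if we increase $a$ and $c$ slightly. After doing
  so, it suffices to homotope $f$ within $\{w\geq c,\ \varphi<b\}$ into
  $\{\varphi\geq a\}$. By Sard's theorem we may assume that $a$ is a
  regular value of $\varphi$, and that $c$ is a regular value both of
  $w$ and of its restriction to $\{\varphi=a\}$. Put
  \[ x=w-c,\quad y=a-\varphi,\quad M=\{x\geq0,\ y\geq0\},\quad
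     M_0=M\cap\{y=0\}. \]
  The set $M$ is compact, and $\{w\geq c,\ \varphi<b\}$ is the union of
  $M$ and $\{w\geq c,\ a\leq\varphi<b\}$ along $M_0$. By cellular
  approximation, it is enough to show that $M$ is obtained from $M_0$,
  up to homotopy equivalence rel $M_0$, by attaching cells of dimension
  at least $\xi$.

  The map $(x,y)$ is a submersion along the compact (possibly empty) set
  $E=\{x=y=0\}$. So for small $s>0$, it exhibits $M\cap\{x+y\leq s\}$ as
  the product of $E$ with the triangle $\{x,y\geq0,\ x+y\leq s\}$. This
  triangle deformation retracts to the union of its sides $\{y=0\}$ and
  $\{x+y=s\}$. Hence $M$ deformation retracts to $M_0\cup M'$, where
  $M'=M\cap\{x+y\geq s\}$.

  Consider the function
  \[ \theta=\frac{y}{x+y}:M'\to[0,1]. \]
  It makes $M'$ a compact cobordism from $\theta^{-1}(0)=M'\cap M_0$ to
  $\theta^{-1}(1)$. The remaining boundary is
  $\{x+y=s\}\cong E\times[0,1]$, and there $\theta$ is the projection to
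  $[0,1]$. By our choice of $a$ and $c$, all critical points of $\theta$
  are interior. Let $z$ be one, and put $\tau=\theta(z)$. The identity
  \[ (x+y)(\theta-\tau)=\mathrm{const}-\big((1-\tau)\varphi+\tau w\big) \]
  shows that the Hessian of $\theta$ at $z$ is a negative multiple of
  the Hessian of the strictly plurisubharmonic function
  $(1-\tau)\varphi+\tau w$. The latter has at least $\xi$ positive
  eigenvalues: every real subspace of $\CC^\xi$ of dimension $\xi+1$
  contains a complex line, and on a complex line it has positive trace.

  Thus the Hessian of $\theta$ has at least $\xi$ negative eigenvalues
  at every critical point. The critical set is compact, so this remains
  true after a $C^2$--small perturbation in the interior which makes
  $\theta$ a Morse function. Morse theory now builds $M'$ from
  $\theta^{-1}(0)$ using cells of dimension at least $\xi$.
\end{proof}

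\subsection{Tame Sets}
The mapping class group does not act on $\overline\T$ in a useful way.
It does, however, preserve the following class of sets.

\begin{defin}
  A subset of $\T$ is \emph{tame} if its closure in $\CC^\xi$ contains
  no cusp.
\end{defin}

By Theorem~\ref{thm:bers}, a set is tame exactly if each of its
sequences has a subsequence converging either in $\T$ or to a point of
$\partial\CG$. Hence compact sets, finite unions of tame sets, and
$\Mod$--translates of tame sets are tame.

\begin{lem}\label{lem:tame}
  Let $A\subset\T$ be tame.
  \begin{enumerate}[a)]
  \item For every $L$, the set $A\cap\{h\leq L\}$ has compact closure in
    $\T$.
  \item For every $\eta>0$ there is $r$ so that $(X\cdot O)\leq r$ for
    all $X\in A$ and $O\in\T$ with $|X-O|\geq\eta$.
  \item For every $r$ there is $\eta\in(0,1]$ so that $|X-O|\geq\eta$
    for all $X\in A$ and $O\in\T$ with $(X\cdot O)\leq r$ and
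    $h(O)\geq1/\eta$.
  \item There is a pluriharmonic function $v:\T\to(-\infty,0]$ so that
    $v\geq-1$ on $A$, and so that $\{v\geq-L\}$ is tame for every $L$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Part a) holds because a sequence on which $h$ is bounded cannot
  converge to a point of $\partial\CG$.

  If b) fails, there are $X_i\in A$ and $O_i$ with $|X_i-O_i|\geq\eta$
  and $(X_i\cdot O_i)\to\infty$. Then $h(X_i)\to\infty$, so along a
  subsequence $X_i$ converges to some $\lambda\in\partial\CG$, and hence
  so does $O_i$. By Theorem~\ref{thm:bers} both sequences converge in
  $\CC^\xi$ to $e^{-1}(\lambda)$, which is a contradiction.

  If c) fails, there are $X_i\in A$ and $O_i$ with
  $(X_i\cdot O_i)\leq r$, $|X_i-O_i|\to0$ and $h(O_i)\to\infty$. Along a
  subsequence both converge in $\CC^\xi$ to a point $z$. It is not a cusp
  since $A$ is tame, and it is not in $\T$ since $h(O_i)\to\infty$. So
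  both sequences converge to $e(z)$, and $(X_i\cdot O_i)\to\infty$, again
  a contradiction.

  For d), list the functions $t_\gamma$ as $t_1,t_2,\ldots$, rescaled so
  that $|t_j|\leq1$ on $\overline\T$. Let $K_j$ be an exhaustion of $\T$
  by compact sets. Since $t_j$ has no zero on the compact set
  $\overline A\cup K_j$, there is $m_j\geq1$ with $\log|t_j|\geq-m_j$
  there. Put
  \[ v=\sum_{j\geq1}\frac{\log|t_j|}{2^jm_j}. \]
  The series converges locally uniformly on $\T$, so $v$ is
  pluriharmonic, and $v\geq-1$ on $A$. All terms are nonpositive. Hence
  on $\{v\geq-L\}$ we have $|t_j|\geq\exp(-2^jm_jL)$ for every $j$, and
  the closure of this set contains no cusp.
\end{proof}

For a tame set $A$, a point $O\in\T$ and a number $r$, put
\[ A(O,r)=\{X\in A:(X\cdot O)\leq r\}. \]
These are the points of $A$ for which the path from $O$ to $X$ via $X_0$
backtracks by at most $r$. The next proposition pushes out a single
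disc. What matters is that $A'$ and $r'$ are independent of $O$, and of
how far we push.

\begin{prop}\label{prop:disc}
  For every tame set $A$ and every $r$, there are a tame set
  $A'\supset A$ and a number $r'\geq r$ with the following property.
  Let $O\in\T$, $a<b$ and $0\leq k\leq\xi-1$. Suppose that
  \[ f:\DD^k\to A(O,r)\cap\{\varphi<b\} \]
  maps $\partial\DD^k$ into $\{\varphi>a\}$. Then $f$ is homotopic rel
  boundary, within $A'(O,r')\cap\{\varphi<b\}$, to a map into
  $\{\varphi>a\}$.
\end{prop}
\begin{proof}
  Take $\eta$ and $v$ from Lemma~\ref{lem:tame} c) and d). Fix
  $z_0\in\CC^\xi$ at distance at least $1$ from $\T$, and let $\Delta$ be
  the Euclidean diameter of $\T\cup\{z_0\}$. Define
  \[ A'=\{v\geq-3\eta^{-2}\Delta^2\}. \]
  This set is tame and contains $A$. Choose $r'\geq\max\{r,1/\eta\}$ so
  that Lemma~\ref{lem:tame} b) holds for $A'$ and $\eta/2$ with bound
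  $r'$.

  Given $O$, put $z=O$ if $h(O)\geq1/\eta$, and $z=z_0$ otherwise. In
  both cases $|X-z|\geq\eta$ for all $X\in A(O,r)$. The function
  \[ w(X)=v(X)+3\eta^{-2}|X-z|^2 \]
  is strictly plurisubharmonic, and $w\geq2$ on $A(O,r)$. By
  Lemma~\ref{lem:lefschetz} with $c=1$, it suffices to show that
  $\{w>1\}\subset A'(O,r')$.

  Suppose that $w(X)>1$. Then $v(X)>-3\eta^{-2}\Delta^2$, so $X\in A'$.
  Since $v\leq0$, we also have $|X-z|>\eta/2$. If $z=O$, this gives
  $(X\cdot O)\leq r'$ by the choice of $r'$. If $z=z_0$, then
  $(X\cdot O)\leq h(O)<1/\eta\leq r'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:push}}
We apply Proposition~\ref{prop:disc} to one simplex at a time, after
moving that simplex near $X_0$ by a mapping class. Put $n=\xi-1$. We
first make the following choices, none of which depends on $U$, $u$ or
$O$.

\begin{itemize}
\item \textbf{(Frames)} Let $K\subset\T$ be a compact set containing a
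  $\Mod$--translate of every subset of $\T_{\epsilon_1}$ of
  $d$--diameter at most $1$. Let
  \[ \Phi=\{\phi\in\Mod:\phi K\cap K\neq\emptyset\},\qquad
     m=\max_{\phi\in\Phi}h(\phi X_0). \]
  The set $\Phi$ is finite and contains the identity. For $\phi\in\Phi$
  we have $(\phi X\cdot\phi Y)\leq(X\cdot Y)+m$.

\item \textbf{(Tame Sets)} Put $A_{-1}=K$ and $r_{-1}=\max_Kh$. For
  $k=0,\ldots,n$, let $A_k$ and $r_k$ be the output of
  Proposition~\ref{prop:disc} for the tame set $\Phi A_{k-1}$ and the
  number $r_{k-1}+m$. Both sequences are increasing.

\item \textbf{(Inner Levels)} By Lemma~\ref{lem:tame} a) there is $a_n$
  so that
  \begin{equation}\label{eq:far}
    h\geq2r_n+r_{-1}+2\quad\text{on}\quad A_n\cap\{\varphi>a_n\}.
  \end{equation}
  Next choose $a_n\leq a_{n-1}\leq\cdots\leq a_0$, in this order, so that
  every $\phi\in\Phi$ maps $\{\varphi>a_{k-1}\}$ into $\{\varphi>a_k\}$.
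  This is possible since $\varphi$ has compact sublevel sets.

\item \textbf{(Outer Levels)} Choose $b_0>\max\{a_0,\max_K\varphi\}$, and
  then $b_0\leq b_1\leq\cdots\leq b_n$, so that every $\phi\in\Phi$ maps
  $\{\varphi<b_{k-1}\}$ into $\{\varphi<b_k\}$.
\end{itemize}

Now let $u$ and $O$ be given. Subdivide $U$ so that the image of each
simplex has $d$--diameter at most $1$. For each simplex $\alpha$, choose
$g_\alpha\in\Mod$ with $u(\alpha)\subset g_\alpha K$, and put
$O_\alpha=g_\alpha^{-1}O$. If $\beta$ is a face of $\alpha$, then
$g_\alpha^{-1}g_\beta\in\Phi$.

We construct a homotopy $H:U\times[0,1]\to\T$ starting at $u$, so that
for each $k$--simplex $\alpha$,
\begin{equation}\label{eq:induction}
  \begin{aligned}
  g_\alpha^{-1}H(\alpha\times[0,1])&\subset
     A_k(O_\alpha,r_k)\cap\{\varphi<b_k\},\\
  g_\alpha^{-1}H(\alpha\times\{1\})&\subset\{\varphi>a_k\}.
  \end{aligned}
\end{equation}
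Suppose that $H$ is defined over the $(k-1)$--skeleton, and let $\alpha$
be a $k$--simplex. Then $H$ is defined on the $k$--disc
\[ B=(\alpha\times\{0\})\cup(\partial\alpha\times[0,1]), \]
whose boundary is $\partial\alpha\times\{1\}$. We claim that
$g_\alpha^{-1}H$ maps $B$ into
\[ (\Phi A_{k-1})(O_\alpha,\,r_{k-1}+m)\cap\{\varphi<b_k\}, \]
and maps $\partial B$ into $\{\varphi>a_k\}$. On $\alpha\times\{0\}$ the
image lies in $K$, where all Gromov products are at most $r_{-1}$, so
the claim holds there. For a $(k-1)$--face $\beta$, apply
$\phi=g_\alpha^{-1}g_\beta\in\Phi$ to the inclusions
\eqref{eq:induction} for $\beta$. Since $\phi O_\beta=O_\alpha$, the
claim on $\beta\times[0,1]$ follows from the choices above.

Proposition~\ref{prop:disc} now gives a homotopy of $g_\alpha^{-1}H|_B$
rel boundary. Translated back by $g_\alpha$, this is an extension of $H$
to $\alpha\times[0,1]$ satisfying \eqref{eq:induction}, and the induction
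is complete.

Let $x\in\alpha$ and put $Y=g_\alpha^{-1}H(x,1)$. By
\eqref{eq:induction} we have $Y\in A_n(O_\alpha,r_n)$ and
$a_n<\varphi(Y)<b_n$. Using \eqref{eq:far}, and then that
$g_\alpha^{-1}u(x)\in K$, we get
\[ \dd(O,H(x,1))=h(O_\alpha)+h(Y)-2(Y\cdot O_\alpha)
   \geq h(O_\alpha)+r_{-1}+2\geq\dd(O,u(x))+2. \]
Define $u'(x)=\Theta(H(x,1))$. By Lemma~\ref{lem:theta}, $u'$ takes
values in $\T_{\epsilon_1}$ and $\dd(O,u'(x))\geq\dd(O,u(x))+1$. Since
$\Theta$ is equivariant, $d(u(x),u'(x))$ is at most the diameter of the
compact set $K\cup\Theta(\{\varphi\leq b_n\})$. \qed

\section{Building Thick Discs}\label{sec:discs}
Iterating Theorem~\ref{thm:push} turns any family of points in $\T$ into
a family of cobounded laminations.

\begin{prop}\label{prop:limit}
  There are constants $\epsilon_0,C_2>0$ depending only on $S$, and for
  every $\epsilon>0$ there is $\delta=\delta(S,\epsilon)>0$, so that the
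  following holds. If $U$ is a polyhedron of dimension at most $\xi-1$
  and $u:U\to\T$ is a map, then there is a map
  $F:U\to\COB_{\epsilon_0}$ so that for all $x\in U$:
  \begin{enumerate}[a)]
  \item $d_\infty(u(x),F(x))\leq C_2\,d_\infty(u(x),Z)$ for every
    $Z\in\partial\CG$;
  \item if $u(x)$ is within $d$--distance $1$ of $R_\lambda$ for some
    $\lambda\in\Th_\epsilon$, then $F(x)\in\Th_\delta$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Put $u_0=\Theta\circ u$, and obtain $u_{j+1}$ from $u_j$ by
  Theorem~\ref{thm:push} with $O=X_0$. For all $x$ and $j$,
  \begin{equation}\label{eq:steps}
    d(u_j(x),u_{j+1}(x))\leq D,\qquad h(u_{j+1}(x))\geq h(u_j(x))+1.
  \end{equation}
  Since $h$ is $1$--Lipschitz for $\dd$, the sequence $(u_j(x))_j$ is
  $D$--fast. Let $F(x)$ be its limit. Theorem~\ref{thm:fast} a) gives
  $\epsilon_0$, depending only on $D$, so that the ray from $u_0(x)$
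  towards $F(x)$ lies in $\T_{\epsilon_0}$. Thus
  $F(x)\in\COB_{\epsilon_0}$.

  Summing the first inequality of \eqref{eq:visual} along the sequence
  gives
  \begin{equation}\label{eq:tail}
    d_\infty(u_j(x),F(x))\leq
    \frac{e^{\kappa D}}{1-e^{-\kappa}}\,e^{-\kappa h(u_j(x))}.
  \end{equation}
  Note that $h(u_j(x))\geq j$. So if $d(u_j(x),u_j(y))\leq1$, then
  \eqref{eq:tail} and \eqref{eq:visual} bound $d_\infty(F(x),F(y))$ by a
  constant times $e^{-\kappa j}$. As each $u_j$ is continuous, $F$ is
  continuous as a map to $\partial\CG$, and hence as a map to $\UE$.
  Since $\dd(u(x),u_0(x))\leq1$, the case $j=0$ of \eqref{eq:tail} bounds
  $d_\infty(u(x),F(x))$ by a constant times $e^{-\kappa h(u(x))}$. The
  second inequality of \eqref{eq:visual} now gives a).

  For b), suppose that $d(u(x),R_\lambda(t))\leq1$ with
  $\lambda\in\Th_\epsilon$. Consider the sequence
  \begin{equation}\label{eq:concat}
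    R_\lambda(0),\,R_\lambda(1),\ldots,R_\lambda(\lfloor t\rfloor),\,
    u_0(x),\,u_1(x),\ldots
  \end{equation}
  The group $\Mod$ acts cocompactly on the closed $1$--neighbourhood of
  $\T_\epsilon$, and $\Theta$ is equivariant. Hence $d(u(x),u_0(x))$ is
  bounded in terms of $\epsilon$, and so are all steps of
  \eqref{eq:concat}. By \eqref{eq:reverse} and
  Theorem~\ref{thm:fast} b), there is $\nu=\nu(\epsilon)$ so that for
  $i\leq j$,
  \[ h(R_\lambda(j))-h(R_\lambda(i))\geq
     \dd(R_\lambda(i),R_\lambda(j))-C_0\geq(j-i)/\nu-\nu-C_0. \]
  Also $h(u_0(x))\geq h(R_\lambda(\lfloor t\rfloor))-3$. Combined with
  \eqref{eq:steps}, this shows that between any two terms of
  \eqref{eq:concat}, $h$ increases at a definite linear rate, up to a
  bounded error. So the sequence is $\nu'$--fast for some $\nu'$
  depending only on $S$ and $\epsilon$. It starts at $X_0$ and converges
  to $F(x)$, and Theorem~\ref{thm:fast} a) gives $F(x)\in\Th_\delta$.
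\end{proof}

To prove the two extension theorems, it remains to choose $u$ so that it
converges to the prescribed boundary values.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $\mathcal{Q}$ be the vector space of integrable holomorphic
  quadratic differentials on $X_0$. Taking vertical laminations
  identifies its unit sphere with $\PML$ \cite{HM}. By Teichm\"uller's
  theorem, $\exp(t\lambda)=R_\lambda(t)$ defines a continuous map
  $\exp:\mathcal{Q}\to\T$. Extend $f$ to a map
  $\tilde f:P\to\mathcal{Q}$ by the Tietze theorem.

  Fix a metric on $P$, and put $U=P\setminus Q$. For $x\in U$, let
  $s(x)$ be its distance to $Q$, let $q(x)\in Q$ be a nearest point, and
  put $\lambda_x=f(q(x))$. By uniform continuity there are
  $s_1>s_2>\cdots$ tending to $0$ so that
  \[ d\big(\exp(t\tilde f(x)),R_{\lambda_x}(t)\big)\leq1
     \quad\text{whenever } s(x)\leq s_j \text{ and } 0\leq t\leq j. \]
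  Let $\tau:(0,\infty)\to[0,\infty)$ be continuous and nonincreasing with
  $\tau(s_j)=j-1$. Define
  \[ t(x)=\tau(s(x)),\qquad u(x)=\exp(t(x)\tilde f(x)). \]
  Then $u:U\to\T$ is continuous, and
  \begin{equation}\label{eq:nearray}
    d\big(u(x),R_{\lambda_x}(t(x))\big)\leq1\quad\text{for all }x\in U.
  \end{equation}
  Define $F$ on $U$ by Proposition~\ref{prop:limit}, and let $F=f$ on
  $Q$. Property i) is immediate. Property ii) follows from
  \eqref{eq:nearray} and part b) of the proposition, where we may assume
  $\delta\leq\epsilon$.

  It remains to check continuity at $q\in Q$. Put $\lambda=f(q)$, and
  let $x_i\in U$ converge to $q$. Then $\lambda_{x_i}\to\lambda$ and
  $t(x_i)\to\infty$. Fix $T>0$. For large $i$ we have $t(x_i)\geq T$ and
  $d(R_{\lambda_{x_i}}(T),R_\lambda(T))\leq1$. Applying
  \eqref{eq:reverse} to the points $X_0$, $R_{\lambda_{x_i}}(T)$ and
  $R_{\lambda_{x_i}}(t(x_i))$, and using \eqref{eq:nearray}, we find
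  \[ (R_\lambda(T)\cdot u(x_i))\geq h(R_\lambda(T))-C_0-3. \]
  Therefore
  \[ \limsup_{i\to\infty}d_\infty(u(x_i),\lambda)\leq
     e^{\kappa(C_0+3)}e^{-\kappa h(R_\lambda(T))}
     +d_\infty(R_\lambda(T),\lambda). \]
  The right hand side tends to $0$ as $T\to\infty$, by
  Theorem~\ref{thm:cg} b). So $u(x_i)\to\lambda$, and part a) of the
  proposition with $Z=\lambda$ shows that $F(x_i)\to\lambda$ in
  $\partial\CG$. All these laminations lie in $\UE$, so they also
  converge in $\PML$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
  Any visual metric is bilipschitz to a power of $d_\infty$, so we may
  work with $d_\infty$. Let $s>0$ be the diameter of $f(\Sph^k)$.
  Triangulate the open unit ball $U\subset\DD^{k+1}$ so that the
  diameters of the simplices tend to $0$ near $\Sph^k$. For each vertex
  $y$, let $q(y)\in\Sph^k$ be a nearest point, and choose $u(y)\in\T$
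  with
  \[ d_\infty\big(u(y),f(q(y))\big)\leq s\cdot|y-q(y)|. \]
  Order the vertices. Extend $u$ over the simplices by induction on the
  dimension, coning from the image of the first vertex along
  Teichm\"uller geodesics. These depend continuously on their endpoints,
  so $u$ is continuous.

  If $Y\in[X,Z]$, then \eqref{eq:reverse} gives
  $(X\cdot Y)\geq(X\cdot Z)-C_0$, and so
  $d_\infty(X,Y)\leq C_1e^{\kappa C_0}d_\infty(X,Z)$. By induction on the
  dimension there is thus $C_3=C_3(S)$ so that for each point $x$ of a
  simplex with ordered vertices $y_0,\ldots,y_l$,
  \[ d_\infty(u(x),u(y_0))\leq
     C_3\max_{0\leq i,j\leq l}d_\infty(u(y_i),u(y_j)). \]
  The maximum is at most $3s$. By continuity of $f$, it tends to $0$ as
  the simplex approaches $\Sph^k$. Hence $u(U)$ lies within $(3C_3+1)s$
  of $f(\Sph^k)$, and $u(x)\to f(q)$ as $x\to q\in\Sph^k$. By
  Proposition~\ref{prop:limit} a), the resulting map $F$ has the same two
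  properties, with a larger constant. It is the required extension.
\end{proof}

\section{Reflections and Essential Spheres}\label{sec:sharp}
In this section we show that the range of dimensions cannot be enlarged.
By Section~\ref{sec:teich}, the statement of Theorem~\ref{thm:sharp} is
independent of the basepoint, and we choose a symmetric one.

Take a compact planar Riemann surface with $g+1$ boundary circles, mark
$p$ points on its boundary, and double it. Removing the marked points
gives a Riemann surface $X_0\in\T$. It has an antiholomorphic involution
$\iota$, whose fixed set separates it into two halves.

The involution acts on $\T$ as an isometry which fixes $X_0$ and
preserves systole lengths. Hence its action on $\PML$ preserves each
$\Th_\epsilon$ and each $\COB_\epsilon$. If $\PML$ is identified with the
unit sphere in $\mathcal{Q}$, this action is given by
$q\mapsto\overline{\iota^*q}$. That is a conjugate-linear involution of
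$\mathcal{Q}\cong\CC^\xi$. Its eigenspaces $\mathcal{Q}^+$ and
$\mathcal{Q}^-=i\mathcal{Q}^+$ therefore both have real dimension $\xi$.

\begin{lem}\label{lem:real}
  The vertical foliation of a nonzero $q\in\mathcal{Q}^+$ is not filling.
\end{lem}
\begin{proof}
  Suppose that it is, and let $l$ be a leaf which meets no singularity.
  Then $l$ is an injectively immersed line, and both of its ends are
  dense. So $l$ passes between the two halves of $X_0$ infinitely often,
  and contains at least two fixed points of $\iota$. Now $\iota$
  preserves the vertical foliation and the flat metric of $q$. It thus
  restricts to an isometry of the line $l$ with two fixed points, which
  must be the identity. Hence $l$ lies in the fixed set of $\iota$,
  contradicting density.
\end{proof}

Write $q^-$ for the component of $q$ in $\mathcal{Q}^-$, and identify the
unit sphere of $\mathcal{Q}^-$ with $\Sph^{\xi-1}$. By the lemma, we
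obtain a map
\[ \pi:\FIL\to\Sph^{\xi-1},\qquad\pi(q)=q^-/\|q^-\|, \]
which satisfies $\pi(\iota\lambda)=-\pi(\lambda)$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
  For $k=0,\ldots,\xi-1$ we construct $\delta_k>0$ and maps
  \[ \sigma_k:\Sph^k\to\Th_{\delta_k}\cap\COB_{\epsilon_0}
     \quad\text{with}\quad\sigma_k(-x)=\iota\sigma_k(x). \]
  The set $\COB_{\epsilon_0}$ is nonempty by
  Proposition~\ref{prop:limit}. For $\sigma_0$, take any of its points
  together with the image under $\iota$. Given $\sigma_k$ with
  $k\leq\xi-2$, regard $\Sph^k$ as the equator of $\Sph^{k+1}$. Extend
  $\sigma_k$ over the upper hemisphere by Theorem~\ref{thm:main}, and
  over the lower hemisphere by the rule
  $\sigma_{k+1}(-x)=\iota\sigma_{k+1}(x)$.

  Put $\sigma=\sigma_{\xi-1}$. Then $\pi\circ\sigma$ is an odd self-map
  of $\Sph^{\xi-1}$, so it has odd degree by Borsuk's theorem. In
  particular, $\sigma$ is not null-homotopic in $\FIL$.

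  The map $\FIL\to\partial\CG$ is a closed surjection of metrisable
  spaces with compact contractible fibres. By the Vietoris--Begle theorem
  \cite[Theorem~6.9.15]{Spa}, it induces an isomorphism in integral
  \v{C}ech cohomology. So the pullback under $\pi$ of a generator of
  $H^{\xi-1}(\Sph^{\xi-1})$ comes from a class on $\partial\CG$. The
  pullback of this class under $\sigma$ is an odd multiple of the
  generator. Hence $\sigma$ is not null-homotopic in $\partial\CG$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sets}]
  If $f$ takes values in $Y$, then so does the extension in
  Theorem~\ref{thm:main}, by i). The case $(P,Q)=(\DD^{k+1},\Sph^k)$
  shows that $Y$ is $(\xi-2)$--connected, and Theorem~\ref{thm:sharp}
  shows that $\pi_{\xi-1}(Y)\neq0$.

  Suppose that local connectivity fails at $\lambda\in Y$ in some degree
  $k\leq\xi-2$. Then there are a neighbourhood $W\subset Y$ of $\lambda$
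  and maps $f_i:\Sph^k\to W$ which converge uniformly to $\lambda$, none
  of which is null-homotopic in $W$. Choose disjoint closed balls
  $B_i\subset\DD^{k+1}$ shrinking to a point $x$ outside all of them. On
  the closed set $Q=\{x\}\cup\bigcup_i\partial B_i$, define $f$ by
  $f(x)=\lambda$ and $f|_{\partial B_i}=f_i$. The extension given by
  Theorem~\ref{thm:main} is continuous at $x$. It therefore maps $B_i$
  into $W$ for large $i$, which is a contradiction.
\end{proof}

\section{Morse Boundaries}\label{sec:morse}
The Morse boundary $\partial_M\T$ is the direct limit, over all Morse
gauges $N$, of the spaces of $N$--Morse rays starting at $X_0$, each
with the compact-open topology \cite{Cor}. A Teichm\"uller ray is Morse
exactly if it is thick, and the gauge and the thickness bound each other
(see \cite{Minsky}, \cite[Section~4]{Cor} and
\cite[Section~5]{Thick}). Hence
\[ \partial_M\T=\varinjlim_j\Th_{1/j}, \]
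where each compact set $\Th_{1/j}$ has its topology as a subset of
$\PML$. The Morse boundary of the mapping class group is homeomorphic to
$\partial_M\T$ by \cite[Theorem~4.12]{Cor}.

\begin{proof}[Proof of Corollary~\ref{cor:morse}]
  A compact subset of the direct limit of an increasing sequence of
  compact Hausdorff spaces lies in one of them. So a map
  $\Sph^k\to\partial_M\T$ is a continuous map into some $\Th_\epsilon$.
  If $k\leq\xi-2$, it is null-homotopic in $\Th_\delta$ by
  Theorem~\ref{thm:main}, and therefore in $\partial_M\T$.

  The sphere $\sigma$ of Theorem~\ref{thm:sharp} is continuous as a map
  to $\partial_M\T$. It is essential there, because the inclusion
  $\partial_M\T\to\FIL$ is continuous.

  Finally, let $W$ be a path component of an open set
  $W'\subset\partial_M\T$. Suppose that $\lambda_i\to\lambda$ in
  $\Th_\epsilon$, with $\lambda\in W$. Theorem~\ref{thm:main} gives a
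  path $F:[0,1]\to\Th_\delta$ with $F(0)=\lambda$ and $F(1/i)=\lambda_i$.
  An initial segment of this path lies in $W'$, so $\lambda_i\in W$ for
  large $i$. Thus $W\cap\Th_\epsilon$ is open in $\Th_\epsilon$ for every
  $\epsilon$. This means that $W$ is open, and so $\partial_M\T$ is
  locally path-connected.
\end{proof}

\begin{thebibliography}{BBCM13}

\bibitem[AF59]{AF}
A.~Andreotti and T.~Frankel.
The Lefschetz theorem on hyperplane sections.
{\em Ann. of Math.}, 69:713--717, 1959.

\bibitem[BBCM13]{BBCM}
J.~Brock, K.~Bromberg, R.~Canary, and Y.~Minsky.
Convergence properties of end invariants.
{\em Geom. Topol.}, 17:2877--2922, 2013.

\bibitem[BCM12]{BCM}
J.~Brock, R.~Canary, and Y.~Minsky.
The classification of Kleinian surface groups, II: The ending lamination
conjecture.
{\em Ann. of Math.}, 176:1--149, 2012.

\bibitem[BE64]{BE}
L.~Bers and L.~Ehrenpreis.
Holomorphic convexity of Teichm\"uller spaces.
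{\em Bull. Amer. Math. Soc.}, 70:761--764, 1964.

\bibitem[Ber70]{Bers}
L.~Bers.
On boundaries of Teichm\"uller spaces and on Kleinian groups. I.
{\em Ann. of Math.}, 91:570--600, 1970.

\bibitem[BH99]{BH}
M.~Bridson and A.~Haefliger.
{\em Metric spaces of non-positive curvature}.
Springer, 1999.

\bibitem[BM91]{BM}
M.~Bestvina and G.~Mess.
The boundary of negatively curved groups.
{\em J. Amer. Math. Soc.}, 4:469--481, 1991.

\bibitem[Bon86]{Bon}
F.~Bonahon.
Bouts des vari\'et\'es hyperboliques de dimension 3.
{\em Ann. of Math.}, 124:71--158, 1986.

\bibitem[CH24a]{Paths}
J.~Chaika and S.~Hensel.
Path-connectivity of the set of uniquely ergodic and cobounded foliations.
{\em Geom. Dedicata}, 218:109, 2024.

\bibitem[CH24b]{Thick}
J.~Chaika and S.~Hensel.
Path-connectivity of thick laminations, and Markov processes with thick
limit sets.
arXiv:2410.22518, 2024.

\bibitem[Cor17]{Cor}
M.~Cordes.
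Morse boundaries of proper geodesic metric spaces.
{\em Groups Geom. Dyn.}, 11:1281--1306, 2017. With a corrigendum by
M.~Cordes, A.~Sisto, and S.~Zbinden.

\bibitem[CP25]{CP}
R.~Cao and R.~Prakash.
Simple connectivity of spheres in the curve complex.
arXiv:2510.23890, 2025.

\bibitem[Gab09]{Gab09}
D.~Gabai.
Almost filling laminations and the connectivity of ending lamination
space.
{\em Geom. Topol.}, 13:1017--1041, 2009.

\bibitem[Gab14]{Gab14}
D.~Gabai.
On the topology of ending lamination space.
{\em Geom. Topol.}, 18:2683--2745, 2014. Section numbers refer to
arXiv:1105.3648.

\bibitem[GM88]{GM}
M.~Goresky and R.~MacPherson.
{\em Stratified Morse theory}.
Springer, 1988.

\bibitem[Ham10]{Ham}
U.~Hamenst\"adt.
Stability of quasi-geodesics in Teichm\"uller space.
{\em Geom. Dedicata}, 146:101--116, 2010. See also Theorem~2.1 of
arXiv:math/0505244.

\bibitem[HM79]{HM}
J.~Hubbard and H.~Masur.
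Quadratic differentials and foliations.
{\em Acta Math.}, 142:221--274, 1979.

\bibitem[HP11]{HP}
S.~Hensel and P.~Przytycki.
The ending lamination space of the five-punctured sphere is the
N\"obeling curve.
{\em J. Lond. Math. Soc.}, 84:103--119, 2011.

\bibitem[JW10]{JW}
L.~Ji and S.~Wolpert.
A cofinite universal space for proper actions for mapping class groups.
{\em Contemp. Math.}, 510:151--163, 2010.

\bibitem[Kla22]{Kla}
E.~Klarreich.
The boundary at infinity of the curve complex and the relative
Teichm\"uller space.
{\em Groups Geom. Dyn.}, 16:705--723, 2022.

\bibitem[LS09]{LS09}
C.~Leininger and S.~Schleimer.
Connectivity of the space of ending laminations.
{\em Duke Math. J.}, 150:533--575, 2009.

\bibitem[LS14]{LS14}
C.~Leininger and S.~Schleimer.
Hyperbolic spaces in Teichm\"uller spaces.
{\em J. Eur. Math. Soc.}, 16:2669--2692, 2014.

\bibitem[Mas80]{Mas80}
H.~Masur.
Uniquely ergodic quadratic differentials.
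{\em Comment. Math. Helv.}, 55:255--266, 1980.

\bibitem[Mas92]{Mas92}
H.~Masur.
Hausdorff dimension of the set of nonergodic foliations of a quadratic
differential.
{\em Duke Math. J.}, 66:387--442, 1992.

\bibitem[Min96]{Minsky}
Y.~Minsky.
Quasi-projections in Teichm\"uller space.
{\em J. Reine Angew. Math.}, 473:121--136, 1996.

\bibitem[MM99]{MM}
H.~Masur and Y.~Minsky.
Geometry of the complex of curves. I: Hyperbolicity.
{\em Invent. Math.}, 138:103--149, 1999.

\bibitem[Spa66]{Spa}
E.~Spanier.
{\em Algebraic topology}.
McGraw-Hill, 1966.

\bibitem[Wri23]{Wright}
A.~Wright.
Spheres in the curve graph and linear connectivity of the Gromov
boundary.
arXiv:2304.03004, 2023.

\end{thebibliography}

\end{document}
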